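\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,tikz-cd,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\xto}[1]{\xrightarrow{#1}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
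\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{A Rao correspondence for ideals of height three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the even linkage classes of unmixed ideals of height three in a Gorenstein local $\mb C$-algebra by orbits of a Kac-Moody group on the cone over its flag variety. Rao's theorem in height two is the type A analogue. We also prove a structure theorem for grade three perfect ideals with arbitrary Betti numbers. For the three formats of affine type, we identify the linkage classes with singular forms of the loop algebras of $E_7$ and $E_8$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
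\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(R,\mf m)$ be a Gorenstein local ring. Two proper ideals $I,J$ of height $c$ are \emph{linked} if $K:I=J$ and $K:J=I$ for an ideal $K$ generated by a regular sequence of length $c$ \cite{PS}. Chains of an even number of links partition the unmixed ideals of height $c$ into \emph{even linkage classes}. The ideals in the class of a complete intersection are called \emph{licci}. In height two the classes are described by Rao's theorem \cite{Rao}, which has the following local form; see \cite{Nollet,Nagel}.

\begin{thm*}
Let $R$ be a regular local ring with infinite residue field. For an unmixed ideal $I$ of height two, choose an extension $0\to R^t\to E\to I\to 0$ whose components generate $\Ext^1(I,R)$. Then $I\mapsto E$ induces a bijection between even linkage classes and reflexive modules $E$ with $\Ext^1(E,R)=0$, taken up to free summands.
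\end{thm*}

In height three there is still a module like $E$, but it is free for every perfect ideal, whereas perfect ideals fall into a great many classes \cite{HU,KMMNP,JM}. The invariants used to separate these classes give necessary conditions for two ideals to be linked. To our knowledge, no complete invariant has been available.

The licci class is understood through the work of Guerrieri, Ni and Weyman, which builds on \cite{W89,W18}. To a perfect ideal with Betti numbers $(1,3+d,2+d+t,t)$ they attach the graph
\[
T=T(d,t)\colon\qquad
\begin{tikzcd}[column sep=small,row sep=small]
x\ar[r,dash]&u\ar[r,dash]\ar[d,dash]&y_1\ar[r,dash]&\cdots\ar[r,dash]&y_d\\
&z_1\ar[r,dash]&z_2\ar[r,dash]&\cdots\ar[r,dash]&z_t
\end{tikzcd}
\]
and ``higher structure maps'' defined on representations of its Kac-Moody algebra. They classify the ideals for which $T$ is a Dynkin diagram in \cite{GNW1}. In \cite{GNW2} they show how the structure maps transform under a link, prove that the ideal is licci exactly when the first of these maps is surjective, and classify the licci ideals. Every non-Dynkin graph occurs for a non-licci ideal \cite{CVW}. The last section of \cite{GNW1} asks how representation theory could describe such ideals, beginning with the Betti numbers $(1,6,8,3)$ and the affine algebra $E_7^{(1)}$.

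In this paper we treat all unmixed ideals of height three, licci or not and perfect or not. To see what form the answer should take, consider Rao's theorem once more. If $I$ has $2+d$ generators, then $E$ is a quotient of $R^{2+d+t}$ of rank $t+1$. Its Pl\"ucker coordinates form an $R$-point $w$ of the affine cone over a Grassmannian, and the generators of $I$ are among them. The coordinates may all lie in $\mf m$, so that $w$ need not define a point of the Grassmannian itself. Changing the generators of $E$ moves $w$ by $\GL_{2+d+t}(R)$. Thus Rao's theorem matches linkage classes with orbits on this cone, for $d$ and $t$ large. The relevant Dynkin diagram is $T$ with the node $x$ removed.

Now restore the node $x$. Let $L$ be the fundamental representation at $x$, with highest weight vector $v$, and let $C$ be the affine cone over the flag variety in the completion of $L$. An $R$-point $w$ of $C$ has coordinates
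\[
w_1,w_2,w_3,\qquad a_1,\dots,a_d,\qquad b_1,\dots,b_t,\qquad\dots
\]
and we set $K(w)=(w_1,w_2,w_3)$, $I(w)=K(w)+(a_1,\dots,a_d)$ and $J(w)=K(w)+(b_1,\dots,b_t)$. Let $\NL(w)$ be the ideal of all the coordinates. A tautological bundle on $C\setminus\{0\}$ yields a reflexive module $E(w)$. We call $w$ \emph{admissible} if
\[
\hgt\NL(w)\ge 3\qquad\text{and}\qquad \Ext^1(E(w),R)=\Ext^1(E(w)^*,R)=0 .
\]
A Kac-Moody group $G(R)$ acts on $C(R)$. Two points are in the same \emph{stable orbit} if they are in the same orbit once $d$ and $t$ are enlarged. Our main result is the following.

\begin{customthm}{\ref{thm:rao}}
Let $R$ be a Gorenstein local $\mb C$-algebra of dimension at least three. Every unmixed ideal of height three equals $I(w)$ for an admissible $w$ such that $w_1,w_2,w_3$ is a regular sequence. The assignment $I\mapsto w$ induces a bijection
\[
\left\{\begin{array}{c}\text{even linkage classes of unmixed}\\ \text{ideals of height three}\end{array}\right\}
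\longleftrightarrow
\left\{\begin{array}{c}\text{stable orbits of}\\ \text{admissible points}\end{array}\right\}.
\]
The ideal is perfect if and only if $E(w)$ is free, and licci if and only if $\NL(w)=R$.
\end{customthm}

For perfect ideals, $w$ plays the role of the first structure map of \cite{GNW1,GNW2}, and the licci criterion is that of \cite{GNW2}. The main new point is that the orbit determines the class. This is not formal: a path between two points of an orbit passes through points at which $w_1,w_2,w_3$ is not a regular sequence, and these do not describe links. We show that such points can be avoided. The argument is modeled on the proof that the chambers opposite a given one in a twin building form a connected set \cite{MR}.

The construction of $w$ does not use Weyman's generic ring, and it also gives a structure theorem for perfect ideals of every format. Let $Y$ be the spectrum of the Kac-Peterson algebra of matrix coefficients of $T$ \cite{KP}. Certain matrix coefficients assemble into a complex $\mb F(A)$ of format $(1,3+d,2+d+t,t)$ for each $A\in Y(R)$.

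\begin{customthm}{\ref{thm:structure}}[abridged]
Over a Noetherian $\mb C$-algebra $R$, the complex $\mb F(A)$ is acyclic whenever the image of its first differential has grade at least three. Up to isomorphism, every resolution of this format of a grade three perfect ideal arises in this way.
\end{customthm}

When $T$ is a Dynkin diagram, $Y$ is the simply connected group and $A$ is essentially the invertible matrix built in \cite[\S4]{GNW1}. It is observed there that the matrices can be defined for any $T$, and we borrow the idea of extending them from the locus where the resolution splits. In general $Y$ has a boundary, and the non-licci ideals are the ones that come from it.

Lastly we determine the orbits for the formats in Table~\ref{tab:affine}, where the invariant becomes a finitely generated object.

\begin{table}[htbp]
\caption{Formats of affine type}\label{tab:affine}
\centering
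\begin{tabular}{cccc}
\toprule
Format & $(d,t)$ & Graph $T$ & Simple Lie algebra $\mf k$\\
\midrule
$(1,6,8,3)$ & $(3,3)$ & $E_7^{(1)}$ & $E_7$\\
$(1,5,9,5)$ & $(2,5)$ & $E_8^{(1)}$ & $E_8$\\
$(1,8,9,2)$ & $(5,2)$ & $E_8^{(1)}$ & $E_8$\\
\bottomrule
\end{tabular}
\end{table}

\begin{customthm}{\ref{thm:affine}}[abridged]
Let $R$ be a regular local $\mb C$-algebra of dimension at least three. For each format in Table~\ref{tab:affine}, the linkage classes containing a perfect ideal with a resolution of that format correspond bijectively to the singular forms of the Lie algebra $\mf k\otimes R[q^{\pm1}]$, up to isomorphism and rescaling of $q$.
\end{customthm}

Here a singular form is a reflexive Lie algebra over $R[q^{\pm1}]$ that is trivial near $q=0$, near $q=\infty$, and over the primes of $R$ of height at most two. For instance, every non-split vector bundle of rank at most six on $\mb P^n$, $n\ge3$, produces a non-licci ideal in $n$ variables with Betti numbers $(1,6,8,3)$.

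We collect the representation theory in \S\ref{sec:background}. The structure theorem is proved in \S\ref{sec:perfect}, and it is extended to arbitrary ideals in \S\ref{sec:ideals}. In \S\ref{sec:classify} we prove the correspondence, along with a cancellation theorem. The affine formats are the subject of \S\ref{sec:affine}, with three technical lemmas left to Appendix~\ref{sec:appendix}. Some open cases are listed in \S\ref{sec:next}.

\section{Representation theory background}\label{sec:background}

We refer to \cite{Kac} for Kac-Moody algebras. The schemes below were studied in \cite{KP,Kashiwara,Mokler}. We include short proofs because we need their points over rings.

\begin{assumption}
All rings are commutative $\mb C$-algebras, and $d,t\ge1$. The unit ideal has infinite grade and height.
\end{assumption}

\subsection{Lie algebras and representations}

Let $\mf g=\mf g(T)$ be the derived Kac-Moody algebra of $T$. It has generators $e_i,f_i$, root lattice $Q$, simple roots $\alpha_i$ and fundamental weights $\omega_i$. For $\lambda=\sum\lambda_i\omega_i$ dominant, the irreducible module with highest weight vector $v_\lambda$ is
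\begin{equation}\label{eq:presentation}
L(\lambda)=\mc U(\mf n^-)\Big/\sum_i\mc U(\mf n^-)f_i^{\lambda_i+1}.
\end{equation}
It is graded by $Q$. We write its weights formally as $\lambda-\beta$, and call the height of $\beta$ the \emph{depth}. Let $L(\lambda)^\vee$ be the restricted dual, and put $\hL(\lambda)_S=\Hom_{\mb C}(L(\lambda)^\vee,S)$ for a ring $S$. We abbreviate $L=L(\omega_x)$ and $v=v_{\omega_x}$.

For $D\subseteq T$, the \emph{top $D$-component} of $L(\lambda)$ is spanned by the weights $\lambda-\beta$ for which $\beta$ involves no $\alpha_i$ with $i\in D$. It is an irreducible $\mf g(T\setminus D)$-module, and we view it both as a subspace and as a quotient. We have
\[
\mf g(T\setminus\{z_1\})=\mf{sl}(F_1)\times\mf{sl}(F_3),\qquad \mf g(T\setminus\{x\})=\mf{sl}(F_2),
\]
where $F_1,F_2,F_3$ have dimensions $3+d$, $2+d+t$ and $t$. The top components that we need are as follows.
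\[
\begin{array}{c|ccc}
& L(\omega_x)&L(\omega_{y_d})&L(\omega_{z_t})\\ \hline
\text{top $x$-component}&\mb Cv&F_2&F_2^*\\
\text{top $z_1$-component}&F_1^*&F_1&F_3^*
\end{array}
\]
We fix these identifications, and bases of weight vectors ordered by depth.

The module $L$ is one-dimensional in each of the depths $0,1,2$. This gives the coordinates $w_1,w_2,w_3$ of a vector $w\in\hL_S$. The remaining coordinates of its top $z_1$-component are $a_1,\dots,a_d$, and those of its top $y_1$-component are $b_1,\dots,b_t$. The ideals $K(w)$, $I(w)$, $J(w)$ and $\NL(w)$ are defined as in \S\ref{sec:intro}.

\subsection{Groups}

Let $\hN^\pm$ be the pro-unipotent groups of the completions of $\mf n^\pm$. Let $\hN^\pm_D$ be the normal subgroup given by the roots that involve some $\alpha_i$ with $i\in D$. Let $\mb T$ be the torus with cocharacter basis $\alpha_i^\vee$, and $G_i$ the group $\SL_2$ at the node $i$.

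A \emph{diagonal automorphism} of $\hL_S$ acts on the weight $\omega_x-\beta$ by $c\,\tau(\beta)$, for some $c\in S^\times$ and $\tau\in\Hom(Q,S^\times)$. Let $B(S)$ be the group generated by these and $\hN^-(S)$. Let $G(S)$ be the group generated by $B(S)$ and all the $G_i(S)$.

For a set $\Lambda$ of one or two nodes, let $G_\Lambda$ be the corresponding group $\SL_2$, $\SL_2\times\SL_2$ or $\SL_3$. It normalizes $\hN^-_{T\setminus\Lambda}$, so $B(S)G_\Lambda(S)=G_\Lambda(S)B(S)$ is a group.

\subsection{The schemes $Y$ and $C$}

Let $\mc A$ be the ring of functions on $\hN^-\times\mb T\times\hN^+$ spanned by the matrix coefficients
\[
A\longmapsto\langle\xi,A\eta\rangle,\qquad \xi\in L(\lambda)^\vee,\ \eta\in L(\lambda).
\]
It is a ring because tensor products of the $L(\lambda)$ are completely reducible, and it is generated by the coefficients of the $L(\omega_i)$. Put $Y=Y_T=\Spec\mc A$. A point $A\in Y(S)$ gives a linear map $L(\lambda)\to\hL(\lambda)_S$ for every $\lambda$. The \emph{big cell} $\hN^-\times\mb T\times\hN^+$ is schematically dense in $Y$. For a diagram of finite type, $Y$ is the simply connected group, by the Peter-Weyl theorem.

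The algebra $\mf g$ acts on $\mc A$ from both sides by derivations. These actions integrate to actions on $Y$ of $G_i$ and $\mb T$ on both sides, of $\hN^-$ on the left, and of $\hN^+$ on the right. For a subdiagram $\Theta$, restricting the $L(\lambda)$ to $\mf g(\Theta)$ gives a map $Y_\Theta\to Y_T$.

Let $C=C_T\subset\hL$ be the spectrum of the subring generated by the functions $\langle\xi,Av\rangle$. Let $C^0$ be the complement of the origin. The group $G(S)$ preserves $C(S)$, and each of its generators lifts to $Y(S)$ along the map $A\mapsto Av$. For a diagonal automorphism the lift is $A\mapsto\tau A\tau^{-1}\alpha_x^\vee(c)$.

Write $\Delta_i(A)$ for the coefficient of $v_{\omega_i}$ in $Av_{\omega_i}$.

\begin{lem}\label{lem:bigcell}
For $D\subseteq T$, multiplication $(n^-,A_0,h,n^+)\mapsto n^-A_0hn^+$ identifies
\[
\hN_D^-\times Y_{T\setminus D}\times\prod_{i\in D}\alpha_i^\vee(\mb G_m)\times\hN_D^+
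\]
with the open subscheme of $Y$ on which the $\Delta_i$, $i\in D$, are invertible. Likewise $(c,n)\mapsto c\,nv$ identifies $\mb G_m\times\hN_x^-$ with the open subscheme of $C$ on which $w_1$ is invertible.
\end{lem}

\begin{proof}
The coordinate ring of the product contains $\mc A[\Delta_i^{-1}:i\in D]$, both being subrings of the ring of the big cell. We must show that they are equal. If $\lambda$ is supported on $D$, then
\[
\langle\xi,Av_\lambda\rangle=\langle\xi,n^-v_\lambda\rangle\prod_i\Delta_i(A)^{\lambda_i}.
\]
By \eqref{eq:presentation}, the map $\mc U(\mf n_D^-)\to L(\lambda)$ is injective in any given depth once the $\lambda_i$, $i\in D$, are large. Hence the functions $\langle\xi,n^-v_\lambda\rangle$ span $\mb C[\hN_D^-]$. The factor $\hN_D^+$ is handled symmetrically. For $j\notin D$, the coefficients of $A$ on the top $D$-component of $L(\omega_j)$ are those of $A_0$ times monomials in the $\Delta_i^{\pm1}$, and these give the factor $Y_{T\setminus D}$. The statement about $C$ is the first step for $D=\{x\}$.
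\end{proof}

The translates of a nonzero vector of $L(\lambda)$ or $L(\lambda)^\vee$ by products of elements of the $G_i(\mb C)$ span the module, by irreducibility. So $C^0$ is covered by translates of the open set in Lemma~\ref{lem:bigcell}. In particular, if $S$ is local, then
\begin{equation}\label{eq:unimodular}
C^0(S)=\{w\in C(S):\NL(w)=S\}=G(S)v .
\end{equation}

\begin{example}
For $d=t=1$ the graph is $D_4$ and $L$ has dimension eight. In suitable coordinates $C$ is the quadric $a_1b_1=w_1c_1+w_2c_2+w_3c_3$. Its equation expresses the inclusion $I(w)J(w)\subseteq K(w)$.
\end{example}

\subsection{The Birkhoff decomposition}

For an extremal weight $\sigma$ of $L$, let $v_\sigma$ be a vector of that weight, and let $s_i$ denote the simple reflections.

\begin{lem}\label{lem:birkhoff}
Let $\kappa$ be a field. Each $w\in C^0(\kappa)$ lies in $B(\kappa)v_\sigma$ for a unique extremal weight $\sigma$, which we call its \emph{type}. For $\gamma\in G_i(\kappa)$, the type of $\gamma w$ is $\sigma$ or $s_i\sigma$. It is the higher of the two, unless the first row of $\gamma$ annihilates a certain nonzero vector of $\kappa^2$ depending on $w$.
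\end{lem}

\begin{proof}
Uniqueness holds because the component of least depth of a vector in $B(\kappa)v_\sigma$ is a multiple of $v_\sigma$. Write such a vector as $w=c\,n\gamma_0v_\sigma$, with $c\in\kappa^\times$, $n\in\hN^-_{T\setminus\{i\}}$ and $\gamma_0\in G_i$ lower unipotent. Then $\gamma w=c\,n'\gamma\gamma_0v_\sigma$ with $n'\in\hN^-$.

The vector $v_\sigma$ generates a symmetric power of $\kappa^2$ under $G_i$, in which it is a power of a basis vector $e$. If the first coordinate of $\gamma\gamma_0e$ is nonzero, then $\gamma\gamma_0v_\sigma$ is a lower unipotent translate of a highest weight vector of this $G_i$-module. Otherwise it is a lowest weight vector. This proves the rule for $\gamma w$. It also shows that $\bigcup_\sigma B(\kappa)v_\sigma$ is stable under $G(\kappa)$, so this union is $C^0(\kappa)$ by \eqref{eq:unimodular}.
\end{proof}

The same proof applies to the translates of $v_\lambda$ in $\hL(\lambda)_\kappa$, for any dominant $\lambda$.

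\section{The structure of perfect resolutions}\label{sec:perfect}

Given $A\in Y(S)$, restrict $A$ to the top $x$-component and project to the top $z_1$-component. On $L(\omega_x)$, $L(\omega_{y_d})$ and $L(\omega_{z_t})$ this gives maps $d_1^*$, $d_2$ and $d_3^*$, and hence a sequence
\[
\mb F(A)\colon\quad 0\to F_3\otimes S\xto{d_3}F_2\otimes S\xto{d_2}F_1\otimes S\xto{d_1}S .
\]
This is the recipe of \cite[\S2]{GNW1}. The image of $d_1$ is $I(Av)$.

The sequence $\mb F(A)$ is unchanged by the group
\[
\mc N=\hN^-_{z_1}\times\hN^+_x,
\]
whose two factors act on the left and on the right. The groups $\SL(F_1)\times\SL(F_3)$ on the left and $\SL(F_2)$ on the right act by changes of basis. For $A=1$, the map $d_2$ identifies the first $d+2$ basis vectors of $F_2$ and $F_1$, the map $d_3$ includes the last $t$ basis vectors of $F_2$, and $d_1$ is the last coordinate. Thus $\mb F(1)$ is split exact.

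Let $X$ be the variety of split exact complexes on these based spaces whose determinant equals that of $\mb F(1)$. It is a single orbit of $\prod\SL(F_i)$. Let $Y^0\subset Y$ be the open set on which $d_1$ is surjective.

\begin{prop}\label{prop:torsor}
The sequence $\mb F(A)$ is always a complex. The map $A\mapsto\mb F(A)$ makes $Y^0$ a Zariski locally trivial $\mc N$-torsor over $X$.
\end{prop}

\begin{proof}
A point of the big cell factors uniquely as $n_z\,s^-h\,s^+n_x$. Here $(n_z,n_x)\in\mc N$ and $h\in\mb T$, while $s^-\in\SL(F_1)\times\SL(F_3)$ is lower unipotent and $s^+\in\SL(F_2)$ is upper unipotent. Its complex is $\mb F(h)$ with the bases changed by $s^\pm$.

The complex $\mb F(h)$ is obtained by rescaling the entries of $\mb F(1)$. The entry of $d_1$, the product of the entries of $d_2$, and the product of the entries of $d_3$ are multiplied by the characters $\omega_x$, $\omega_x+\omega_{z_1}$ and $\omega_{z_1}$ of $h$. So $\mb F(h)\in X$. By density, $\mb F(A)$ is a complex on all of $Y$.

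The same computation shows that the $\Delta_i$ are leading principal minors. Namely, $\Delta_x$ is the first entry of $d_1^*$, the functions $\Delta_{y_d},\dots,\Delta_{y_1},\Delta_u$ are the leading minors of $d_2$ of sizes $1,\dots,d+1$, and $\Delta_{z_t},\dots,\Delta_{z_1}$ are those of $d_3^*$. Let $X^\circ\subset X$ be the open set on which these minors are invertible. The determinant condition makes the leading minor of $d_2$ of size $d+2$ invertible there as well. Gaussian elimination, applied to $d_2$ and then to $d_3^*$, shows that $(s^-,h,s^+)\mapsto\mb F(s^-hs^+)$ is an isomorphism onto $X^\circ$. By Lemma~\ref{lem:bigcell} with $D=T$, the preimage of $X^\circ$ is the big cell. It is therefore a trivial $\mc N$-torsor over $X^\circ$.

The translates of $X^\circ$ by $\prod\SL(F_i)(\mb C)$ cover $X$. It remains to see that the corresponding translates of the big cell cover $Y^0$. At a point of $Y^0$, a left translation makes $\Delta_x$ nonzero. Lemma~\ref{lem:bigcell} with $D=\{x\}$ then gives $A=n^-A_0hn^+$ with $A_0\in\SL(F_2)$, and a right translation moves $A_0$ into the big cell of $\SL(F_2)$.
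\end{proof}

The hypothesis on the grade enters through the next observation.

\begin{lem}\label{lem:trivial}
Let $R$ be Noetherian, and let $U\subseteq\Spec R$ be the complement of the zero set of an ideal of grade at least three. Every morphism from $U$ to an affine scheme extends uniquely to $\Spec R$. Every Zariski locally trivial torsor over $U$ under $\hN^-_{z_1}$, $\hN^+_x$ or $\mc N$ is trivial.
\end{lem}

\begin{proof}
We have $\Gamma(U,\mc O)=R$ and $H^1(U,\mc O)=0$. The first equality gives the first claim. Each of the groups is the limit of a tower of central extensions by vector groups. By the second equality, a section of the torsor can be lifted through each step of the tower.
\end{proof}

\begin{thm}\label{thm:structure}
Let $R$ be a Noetherian $\mb C$-algebra.
\begin{enumerate}
\item If $A\in Y(R)$ and $I=I(Av)$ has grade at least three, then $\mb F(A)$ is a free resolution of $R/I$. So $I$ is the unit ideal or is perfect of grade three.
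\item Let $\mb F$ be a based free resolution of $R/I$ of format $(1,3+d,2+d+t,t)$, where $I$ has grade three. After one basis vector is rescaled by a unit, $\mb F=\mb F(A)$ for some $A\in Y(R)$. This point is unique up to $\mc N(R)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $U=\Spec R\setminus V(I)$. In (1), the complex is split exact on $U$ by Proposition~\ref{prop:torsor}. As $U$ contains all primes $\mf p$ with $\operatorname{depth}R_{\mf p}\le2$, the acyclicity lemma applies.

In (2), the complex is split exact on $U$, and its determinant is a unit of $\Gamma(U,\mc O)=R$. After rescaling, $\mb F$ is a morphism $U\to X$. Its lifts to $Y^0$ are the sections of an $\mc N$-torsor over $U$. By Lemma~\ref{lem:trivial} a section exists, it is unique up to $\mc N(U)=\mc N(R)$, and it extends to $A\in Y(R)$. The equality $\mb F(A)=\mb F$ holds on $U$ and therefore over $R$.
\end{proof}

\section{Points of the cone and linked pairs}\label{sec:ideals}

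Throughout this section $R$ is Noetherian and local.

\subsection{The module $E(w)$}

Let $P=\SL(F_2)\ltimes\hN_x^+$. By Lemma~\ref{lem:bigcell} with $D=\{x\}$ and by left translation, the map $A\mapsto Av$ is a Zariski locally trivial principal $P$-bundle over $C^0$. Let $\mc E$ be the vector bundle associated with the representation $F_2$. Its fiber at $Av$ is $A(F_2)\subset\hL(\omega_{y_d})$, and the fiber of $\mc E^*$ is $A(F_2^*)\subset\hL(\omega_{z_t})$. The complexes $\mb F(A)$ descend to a complex on $C^0$,
\begin{equation}\label{eq:taut}
0\to F_3\otimes\mc O\to\mc E\to F_1\otimes\mc O\to\mc O ,
\end{equation}
which is exact wherever its last map is surjective.

Let $w\in C(R)$, and suppose that $\NL(w)$ has grade at least three. Put
\[
U_w=\Spec R\setminus V(\NL(w)),\qquad E(w)=\Gamma(U_w,w^*\mc E).
\]
Since the generators of $G(R)$ lift to $Y$, the isomorphism class of $E(w)$ depends only on the orbit of $w$. So does the ideal $\NL(w)$. Moreover,
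\begin{equation}\label{eq:free}
E(w)\text{ is free}\iff w=Av\text{ for some }A\in Y(R).
\end{equation}
Indeed, if $E(w)$ is free, then the $P$-bundle over $U_w$ reduces to $\hN_x^+$, and Lemma~\ref{lem:trivial} applies. The converse is clear.

Exchanging the arms $y$ and $z$ identifies $C_{T(d,t)}$ with $C_{T(t,d)}$. We denote this by $w\mapsto w^\sharp$. It exchanges $I$ with $J$, and $E$ with $E^*$.

\subsection{From ideals to points}

Suppose that $I=I(w)$ has grade at least three. Let $Z$ be the kernel of $d_1\colon F_1\otimes R\to R$, and let $U=\Spec R\setminus V(I)$. Taking sections of \eqref{eq:taut} over $U$, and using $H^1(U,\mc O)=0$, we obtain an extension
\begin{equation}\label{eq:ext}
0\to F_3\otimes R\to E(w)\to Z\to0 .
\end{equation}
Its class is an element $\varepsilon(w)=(\varepsilon_1,\dots,\varepsilon_t)$ of $\Ext^1(Z,R)^t=\Ext^3(R/I,R)^t$.

\begin{prop}\label{prop:data}
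Let $d_1\colon F_1\otimes R\to R$ have image $I$ of grade at least three, and let $\varepsilon\in\Ext^3(R/I,R)^t$. There is a point $w\in C(R)$ with top $z_1$-component $d_1$ and with $\varepsilon(w)=\varepsilon$. It is unique up to $\hN^-_{z_1}(R)$.
\end{prop}

\begin{proof}
Choose an extension $0\to F_3\otimes R\to E\to Z\to0$ of class $\varepsilon$. Consider the sheaf on $U$ of pairs $(w,\iota)$, where $w$ is a point of $C$ with top component $d_1$, and $\iota\colon w^*\mc E\to E$ is an isomorphism of extensions.

Locally on $U$, we can choose a basis of $E$ for which $0\to F_3\to E\to F_1\to\mc O$ is a point of $X$. The pairs $(w,\iota)$ then correspond to the lifts of this point to $Y^0$, modulo $\hN_x^+$. By Proposition~\ref{prop:torsor}, the sheaf is a torsor under $\hN^-_{z_1}$. Now apply Lemma~\ref{lem:trivial}.
\end{proof}

If $w_1,w_2,w_3$ is a regular sequence and $K=K(w)$, then the natural map
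\[
\Ext^3(R/I,R)\to\Ext^3(R/K,R)=R/K
\]
is injective with image $(K:I)/K$. The next lemma reads off $\varepsilon(w)$ from the coordinates of $w$. For perfect ideals, compare the description of links in \cite{GNW2}.

\begin{lem}\label{lem:coordinates}
Suppose that $w_1,w_2,w_3$ is a regular sequence, and write $K,I,J$ for the three ideals of $w$. The image of $\varepsilon_j$ in $R/K$ is $b_j$, up to a nonzero constant independent of $w$. Consequently $IJ\subseteq K$, and
\[
(K:I)/J\cong\Ext^1(E(w),R),\qquad (K:J)/I\cong\Ext^1(E(w)^*,R).
\]
\end{lem}

\begin{proof}
Let $V$ be the top $y_1$-component of $L$, and let $\bar w=(w_1,w_2,w_3,b_1,\dots,b_t)\in V\otimes R$. The top $y_1$-component of $L(\omega_{z_t})$ is $V^*$. Dualizing $V^*\to F_3^*$ identifies $F_3$ with the span of the last $t$ basis vectors of $V$. Let $F_1'\subset F_1$ be the three-dimensional subspace on which $d_1$ is given by $w_1,w_2,w_3$.

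The group $\Gamma=\hN^-G_{\{x,u\}}$ acts compatibly on $V$, $V^*$, $F_3$, $F_1$ and $F_1'$. Locally on $\Spec R\setminus V(K)$ we have $w=gv$ with $g\in\Gamma$, by Lemma~\ref{lem:bigcell}. So two $\Gamma$-equivariant constructions agree on this open set once they agree at $v$.

At $v$, the projection $F_2^*\to V^*$ has image $v^\perp$. Hence $w^*\mc E^*$ maps onto $\bar w^\perp$, and dually we obtain an inclusion $(V\otimes\mc O)/\bar w\to w^*\mc E$ under $F_3$. Composing with $d_2$ gives a map
\[
\mc O^3/(w_1,w_2,w_3)\longrightarrow F_1\otimes\mc O,
\]
whose source is the quotient of $\mc O^3$ by the indicated vector. At $v$, this is a $G_u$-equivariant isomorphism onto the two-dimensional space $F_1'\cap\ker d_1$. So is the Koszul differential. By Schur's lemma the two agree up to a constant at $v$, and therefore everywhere.

It follows that, up to this constant, the restriction of \eqref{eq:ext} to the syzygies of $w_1,w_2,w_3$ is
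\[
0\to R^t\to R^{3+t}/R\bar w\to R^3/R(w_1,w_2,w_3)\to0 .
\]
The class of this extension in $(R/K)^t$ is $\pm(b_1,\dots,b_t)$, which proves the first claim. The dual of \eqref{eq:ext} identifies $\Ext^1(E(w),R)$ with the quotient of $\Ext^1(Z,R)=(K:I)/K$ by the $\varepsilon_j$. This gives the first isomorphism, and applying it to $w^\sharp$ gives the second.
\end{proof}

Thus, when $w_1,w_2,w_3$ is a regular sequence, the two $\Ext$ modules vanish exactly when $J=K:I$ and $I=K:J$.

\section{Classification of linkage classes}\label{sec:classify}

In this section $(R,\mf m,k)$ is a Gorenstein local $\mb C$-algebra of dimension at least three. All points $w\in C(R)$ are assumed to satisfy $\hgt\NL(w)\ge3$.

\subsection{Good points and general moves}

For $0\le j\le3$, call $w$ \emph{$j$-good} if $\hgt(w_1,\dots,w_e)\ge e$ for all $e\le j$. Call it \emph{good} if it is $3$-good. At a good point, either $w_1,w_2,w_3$ is a regular sequence or $K(w)=R$.

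For a prime $\mf p$ of height at most two, let $\sigma_w(\mf p)$ be the type of $w$ over $\kappa(\mf p)$, and let $h_w(\mf p)$ be the depth of this weight. For $e\le3$ we have
\begin{equation}\label{eq:depth}
h_w(\mf p)<e\iff(w_1,\dots,w_e)\not\subseteq\mf p .
\end{equation}

Fix $j\le2$ and let $w$ be $j$-good. Its \emph{bad primes} are the primes of height $j$ containing $(w_1,\dots,w_{j+1})$. They are minimal over $(w_1,\dots,w_j)$, so there are finitely many. The \emph{level} of $w$ is
\[
\sum_{\mf p\text{ bad}}\bigl(h_w(\mf p)-j\bigr).
\]
It vanishes exactly when $w$ is $(j+1)$-good.

A \emph{move of type $i$} replaces $w$ by $b\gamma w$, with $b\in B(R)$ and $\gamma\in G_i(R)$. The two points are then \emph{adjacent}. A statement holds for a \emph{general} move if it holds whenever the first row of $\gamma$ reduces to a point outside some finite subset of $\mb P^1(k)$. A \emph{residue of type $\Lambda$} is an orbit of $B(R)G_\Lambda(R)$. We will use the following evident fact.
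\begin{equation}\label{eq:types}
\parbox{0.85\textwidth}{The ideals $(w_1)$, $(w_1,w_2)$ and $(w_1,w_2,w_3)$ can be changed only by moves of type $x$, of type $u$, and of type $y_1$ or $z_1$, respectively.}
\end{equation}

\begin{lem}\label{lem:general}
Let $w$ be $j$-good, and let $\Sigma$ be a finite set of primes of height at most two. The result $w'$ of a general move of type $i$ has the following properties.
\begin{enumerate}
\item For $\mf p\in\Sigma$, the weight $\sigma_{w'}(\mf p)$ is the higher of $\sigma_w(\mf p)$ and $s_i\sigma_w(\mf p)$.
\item The point $w'$ is $j$-good, its bad primes are bad for $w$, and its level is at most that of $w$. The level drops if $\langle\sigma_w(\mf p),\alpha_i^\vee\rangle<0$ for some bad prime $\mf p$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider two unimodular rows that annihilate the same nonzero vector of $\kappa(\mf p)^2$. Their determinant lies in $\mf p\subseteq\mf m$, so they have the same image in $\mb P^1(k)$. Hence (1) follows from Lemma~\ref{lem:birkhoff}.

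For (2), enlarge $\Sigma$ to contain the finitely many primes of height $e$ over $(w_1,\dots,w_e)$, for $0\le e\le j$. By (1), the function $h$ does not increase on $\Sigma$. If $\mf p\notin\Sigma$ has height $e\le j$, then $h_w(\mf p)\le e-1\le1$ by \eqref{eq:depth}. A simple reflection takes an extremal weight of depth $0$ to depth at most $1$, and one of depth $1$ to depth at most $2$. So $h_{w'}(\mf p)\le e$. All the claims now follow from (1) and \eqref{eq:depth}.
\end{proof}

\subsection{Connectedness}

We keep $j\le2$ fixed. Let $\mc C_{<n}$ be the set of $j$-good points of level less than $n$. A set of points is \emph{connected} if any two of them are joined by a sequence of moves within the set.

\begin{lem}\label{lem:ranktwo}
The intersection of $\mc C_{<n}$ with a residue of type $\Lambda$, $|\Lambda|\le2$, is connected.
\end{lem}

\begin{proof}
Take two points of the intersection, and let $\Sigma$ be the set of primes that are bad for either one. Call a point of the residue \emph{extreme} if its type at each $\mf p\in\Sigma$ is dominant for $\Lambda$. All extreme points have the same type at $\mf p$. By Lemma~\ref{lem:general}, general moves of types in $\Lambda$ stay in $\mc C_{<n}$ and keep the bad primes in $\Sigma$. They also lead to extreme points, and preserve this property. So we may assume that the two points are extreme.

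If $|\Lambda|=1$, they are adjacent. If $\Lambda$ consists of two non-adjacent nodes, the residue modulo $B(R)$ is parametrized by $\mb P^1(R)\times\mb P^1(R)$. We can then move the first coordinates of both points to a common general value, after which they are adjacent.

Suppose that $G_\Lambda=\SL_3$, and fix a point $w^0$ of the residue. Modulo $B(R)$, the point $\gamma w^0$ depends only on the flag $(p,\ell)$ in $\mb P^2(R)$ given by the first row and the first two rows of $\gamma$. One type of move changes $p$, and the other changes $\ell$.

Over $\kappa(\mf p)$, write $w^0=c\,ngv_\sigma$ with $c\ne0$, $n\in\hN^-_{T\setminus\Lambda}$, $g\in\SL_3$ and $\sigma$ dominant for $\Lambda$. The coefficient of $v_\sigma$ in $\gamma w^0$ is $c$ times a monomial in the two leading principal minors of $\gamma g$. Therefore being extreme is a condition on $p$ together with a separate condition on $\ell$.

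Let our two points correspond to $(p,\ell)$ and $(p',\ell')$. After a general move of $\ell$ and then a general move of $p$, we may assume that $p$ does not lie on $\ell'$ modulo $\mf m$. The lines $\ell''$ through $p$ then correspond bijectively to the points $p''=\ell''\cap\ell'$ of $\ell'$, compatibly with reduction modulo $\mf m$. As $k$ is infinite, we can choose $\ell''$ so that the first and last steps of
\[
(p,\ell)\longrightarrow(p,\ell'')\longrightarrow(p'',\ell'')\longleftarrow(p'',\ell')\longleftarrow(p',\ell')
\]
are both general moves.

It remains to check that the middle flag lies in $\mc C_{<n}$. It is extreme, because its two neighbors are. The nodes $y_1$ and $z_1$ are not both in $\Lambda$. So by \eqref{eq:types}, each ideal $(w_1,\dots,w_e)$ of the middle flag agrees with the corresponding ideal of one of its neighbors. Hence it is $j$-good and has the same bad primes as one neighbor. These lie in $\Sigma$, so it also has the same level as that neighbor.
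\end{proof}

\begin{prop}\label{prop:connected}
The good points of a $G(R)$-orbit form a nonempty connected set.
\end{prop}

\begin{proof}
Every point is $0$-good, and an orbit is connected. Assume that the $j$-good points are nonempty and connected. We prove the same for those of level zero.

Say that $i$ \emph{lowers} $w$ if $\langle\sigma_w(\mf p),\alpha_i^\vee\rangle<0$ for some bad prime $\mf p$. If $w$ has positive level, then some $i$ lowers it, because $\omega_x$ is the only dominant extremal weight. By Lemma~\ref{lem:general}, $w$ is then adjacent to a point of smaller level. In particular, points of level zero exist. Note also:
\begin{itemize}
\item[$(*)$] If the residue of type $\Lambda$ through $w$ contains a $j$-good point of smaller level, then some $i\in\Lambda$ lowers $w$.
\end{itemize}
For otherwise each $\sigma_w(\mf p)$ with $\mf p$ bad is the highest weight in its orbit under the Weyl group of $\Lambda$. By Lemma~\ref{lem:birkhoff}, no point of the residue then has a smaller value of $h(\mf p)$.

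It suffices to show, for $n\ge1$, that two points of $\mc C_{<n}$ that are connected in $\mc C_{<n+1}$ are connected in $\mc C_{<n}$. For $w\in\mc C_{<n+1}$, let $\varphi(w)$ be the connected component of $\mc C_{<n}$ containing a point equal or adjacent to $w$. Such a point exists. Any two such points lie in a residue with $|\Lambda|\le2$, so $\varphi$ is well defined by Lemma~\ref{lem:ranktwo}.

Let $w,w'\in\mc C_{<n+1}$ differ by a move of type $i$. If one of them lies in $\mc C_{<n}$, then $\varphi(w)=\varphi(w')$ by definition. If both have level $n$, choose $i'$ lowering $w$. The residue of type $\{i,i'\}$ then contains a neighbor of $w$ in $\mc C_{<n}$. By $(*)$ it also contains a neighbor of $w'$ in $\mc C_{<n}$. Lemma~\ref{lem:ranktwo} gives $\varphi(w)=\varphi(w')$ again. Thus $\varphi$ is constant along paths in $\mc C_{<n+1}$, as required.
\end{proof}

\subsection{The correspondence}

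An inclusion $T\subseteq T'$ of our graphs identifies $L_T$ with a top component of $L_{T'}$. This gives $C_T(R)\subseteq C_{T'}(R)$, compatibly with the group actions. The ideals $K$, $I$, $J$ and $\NL$ of a point do not change. By Proposition~\ref{prop:connected} and Lemma~\ref{lem:coordinates}, admissibility does not change either.

\begin{thm}\label{thm:rao}
Every unmixed ideal $I\subset R$ of height three equals $I(w)$ for an admissible $w$ such that $w_1,w_2,w_3$ is a regular sequence. One can take $w\in C_{T(d,t)}(R)$ whenever $I$ is generated by $3+d$ elements and $\Ext^3(R/I,R)$ by $t$ elements.

The assignment $I\mapsto w$ induces a bijection between even linkage classes of unmixed ideals of height three and stable orbits of admissible points. The ideal is perfect if and only if $E(w)$ is free, and licci if and only if $\NL(w)=R$.
\end{thm}

\begin{proof}
\emph{Existence.} Choose generators of $I$ whose first three form a regular sequence $K$, and generators $\varepsilon_j$ of $\Ext^3(R/I,R)$. Proposition~\ref{prop:data} gives a point $w$, and $J(w)=K:I$ by Lemma~\ref{lem:coordinates}. Since $R$ is Gorenstein and $I$ is unmixed, $I=K:J(w)$. So $w$ is admissible.

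\emph{Independence of the choices.} Let $w,w'$ be two such points for $I$, taken in the same $C_T(R)$. Over a local ring, two generating tuples of a module that have the same length differ by an invertible matrix. The groups $G_i(R)$ for $i\in\{x,u,y_1,\dots,y_d\}$, together with the diagonal automorphisms, realize all of $\GL(F_1\otimes R)$ on the top $z_1$-component. So we may assume that $w$ and $w'$ have the same $d_1$.

The tuples $b$ and $b'$ now both generate $(K:I)/K$. Using the $G_{z_j}(R)$ with $j\ge2$ and a diagonal automorphism at $z_t$, we can arrange that $b\equiv b'\pmod K$ without changing $d_1$. Then $\varepsilon(w)=\varepsilon(w')$ by Lemma~\ref{lem:coordinates}. By Proposition~\ref{prop:data}, $w'\in\hN^-_{z_1}(R)w$.

\emph{Evenly linked ideals have the same orbit.} Suppose that $I$ and $I'$ are both linked to $J$. Choose $w$ and $w'$ using the regular sequences of the two links. Then $w^\sharp$ and $w'^\sharp$ are both points for $J$. They are stably equivalent by the previous step, and hence so are $w$ and $w'$.

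\emph{Injectivity.} Suppose that the points of $I$ and $I'$ lie in the same orbit. By Proposition~\ref{prop:connected} they are joined by a path of good points, all of them admissible. At each point of the path, $J=K:I$ and $I=K:J$. A move of type other than $z_1$ preserves $I$, and a move of type $z_1$ preserves $J$. If $\NL(w)\ne R$, all these ideals are proper, and the path is a chain of an even number of links from $I$ to $I'$.

If $\NL(w)=R$, join $w$ by a path of good points to $v$, using \eqref{eq:unimodular}. Consider the first point of the path at which one of the two ideals is the unit ideal. The other one is then a complete intersection, and it is linked to $I$ in finitely many steps. So $I$ is licci, and likewise $I'$. The licci ideals form a single even class.

\emph{Surjectivity.} If $I=K$ is a complete intersection, then $J(w)=R$. So the licci class corresponds to the orbit \eqref{eq:unimodular}. Any other admissible orbit contains a good point $w$, by Proposition~\ref{prop:connected}. There $I(w)=K(w):J(w)$ is proper, and hence unmixed of height three.

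\emph{Perfection.} If $E(w)$ is free, then \eqref{eq:ext} shows that $I$ is perfect. If $I$ is perfect, then $E(w)$ has projective dimension at most one. It is free because $\Ext^1(E(w),R)=0$.
\end{proof}

Applying the theorem to the localizations of $R$ shows that $V(\NL(w))$ is the non-licci locus of $I$. The ideals that are oddly linked to $I$ form the class of $w^\sharp$.

\subsection{Cancellation}

For perfect ideals, one can often avoid enlarging the graph. Call $A\in Y_\Theta(R)$ \emph{primitive} if it vanishes modulo $\mf m$ on $L(\omega_i)$ for every $i\in\Theta$. It then vanishes modulo $\mf m$ on $L(\lambda)$ for all $\lambda\ne0$. Note that $\Theta$ cannot be a Dynkin diagram.

\begin{thm}\label{thm:cancel}
Let $A\in Y_\Theta(R)$ and $A'\in Y_{\Theta'}(R)$ be primitive. If $Av$ and $A'v$ lie in the same stable orbit, then $\Theta=\Theta'$, and they lie in the same $G_\Theta(R)$-orbit.
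\end{thm}

\begin{proof}
Choose $T$ containing both graphs, and $g\in G_T(R)$ with $A'v=gAv$. View $A$ and $A'$ in $Y_T(R)$, and write $gA$ for the lifted action. Two lifts of a point differ by $P$ over $U_w$, so Lemma~\ref{lem:trivial} gives
\begin{equation}\label{eq:twosided}
A'=(gA)p,\qquad p\in P(R).
\end{equation}

Modulo $\mf m$, the operator $A$ is the projection of $L_T(\lambda)$ onto its $\mf g(\Theta)$-invariants. Let $D$ be the set of nodes outside $\Theta$ that are adjacent to it. As $\Theta$ is not of finite type, there is $c=\sum_{i\in\Theta}c_i\alpha_i^\vee$ with all $c_i>0$ and $\langle\alpha_i,c\rangle\le0$ for all $i\in\Theta$ \cite[Theorem 4.3]{Kac}. The same inequality then holds for all $i\in T$, and it is strict for $i\in D$. If $\lambda-\beta$ is the weight of an invariant vector, then $\langle\lambda-\beta,c\rangle=0$. So $\lambda$ is supported outside $\Theta$, and $\beta$ involves no node of $D$.

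It follows that $\Theta$ is the set of $i$ for which $A$ vanishes modulo $\mf m$ on $L_T(\omega_i)$. By \eqref{eq:twosided}, $\Theta=\Theta'$. It also follows that, for $\lambda=\sum_{i\in D}\omega_i$, both $A$ and $A'$ have image $kv_\lambda$ on $L_T(\lambda)$ modulo $\mf m$.

For $A_1$ in the orbit of $A$, define its level to be the depth of the type of $A_1v_\lambda$ modulo $\mf m$. Level zero means that the $\Delta_i(A_1)$, $i\in D$, are units. Both $A$ and $gA$ have level zero, the latter by \eqref{eq:twosided}. The proofs of Lemma~\ref{lem:ranktwo} and Proposition~\ref{prop:connected} apply here, with the single prime $\mf m$ in place of the bad primes and no goodness condition to check. They show that $A$ and $gA$ are joined by a path of points of level zero.

Let $\pr$ be the projection to the top $D$-component of $\hL_T$, which is $\hL_\Theta$. We claim that the $G_\Theta(R)$-orbit of $\pr(A_1v)$ is constant along this path. This is clear for elements of $B(R)$, and for $G_i(R)$ with $i\notin D$.

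Let $\gamma\in G_i(R)$ with $i\in D$, and suppose that $A_1$ and $\gamma A_1$ have level zero. By Lemma~\ref{lem:bigcell} there is $n\in\hN^-(R)$ with
\[
A_1v=n\cdot\pr(A_1v),\qquad A_1v_\lambda\in R^\times nv_\lambda .
\]
Write $\gamma n=n'\gamma'$ with $n'\in\hN^-(R)$ and $\gamma'\in G_i(R)$. Since $\gamma A_1$ has level zero, the upper left entry of $\gamma'$ is a unit. So $\gamma'$ is a lower triangular matrix times an upper unipotent one, and the latter fixes the top $D$-component. Therefore $\gamma A_1v\in B(R)\pr(A_1v)$, which proves the claim. At the two ends of the path, $\pr(A_1v)$ equals $Av$ and $A'v$.
\end{proof}

\section{The affine formats}\label{sec:affine}

Now let $R$ be a regular local $\mb C$-algebra of dimension at least three, and let $T$ and $\mf k$ be as in Table~\ref{tab:affine}. Then $\mf g$ is a central extension of $\mf k[q^{\pm1}]$, with $q$ of positive degree. The construction below is a version of the familiar relation between affine flag varieties and principal bundles on $\mb P^1$.

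\begin{defn}\label{def:singular}
A \emph{singular form} of $\mf k\otimes R[q^{\pm1}]$ is a Lie algebra $\mc L$ over $R[q^{\pm1}]$, finitely generated and reflexive as a module, such that:
\begin{enumerate}
\item $\mc L\otimes R\ls q\cong\mf k\otimes R\ls q$ and $\mc L\otimes R\ls{q^{-1}}\cong\mf k\otimes R\ls{q^{-1}}$;
\item $\mc L_{\mf p}\cong\mf k\otimes R_{\mf p}[q^{\pm1}]$ for every prime $\mf p\subset R$ of height at most two.
\end{enumerate}
Two singular forms are \emph{equivalent} if they are isomorphic after a substitution $q\mapsto cq$ with $c\in R^\times$.
\end{defn}

\begin{thm}\label{thm:affine}
The linkage classes that contain a perfect ideal of height three with deviation at most $d$ and type at most $t$ correspond bijectively to the equivalence classes of singular forms of $\mf k\otimes R[q^{\pm1}]$. The non-licci locus of the ideal is the set of primes $\mf p$ for which $\mc L_{\mf p}\not\cong\mf k\otimes R_{\mf p}[q^{\pm1}]$.
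\end{thm}

Here a linkage class allows chains of links of either parity.

\subsection{The setup of the proof}

Let $H=\Aut(\mf k)$. The group $G(S)$ acts on $\mf k\otimes S\ls{q^{-1}}$ through $H(S\ls{q^{-1}})$ and the substitutions $q\mapsto cq$. In type $E_7$ there is an element $\rho\in H(\mb C[q^{\pm1}])$ that exchanges the arms $y$ and $z$ of the diagram. It acts on $C$ as $w\mapsto w^\sharp$, up to a diagonal automorphism. In type $E_8$ put $\rho=1$. By Lemma~\ref{lem:generation}, every element of $H(R\ls{q^{-1}})$ comes from $G(R)$ or from $G(R)\rho$.

For $w\in C(S)$ define
\[
\mf s(w)=\{\xi\in\mf k\otimes S\ls{q^{-1}}:\xi w\in Sw\}.
\]
This makes sense because the center of $\mf g$ acts on $L$ by scalars. We have $\mf s(v)=\mf q\otimes S$, where $\mf q\subset\mf k[q^{\pm1}]$ is the image of the positive maximal parabolic at $x$. It is a $\mb C[q]$-lattice preserved by $\rho$, and $\mf q/q\mf q$ has semisimple quotient $\mf{sl}(F_2)$. Write $\widehat{\mf q}_S$ for the $q$-adic completion of $\mf q\otimes S$.

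A vector of $\hL$ that spans a $\mf q$-stable line is killed by all the $e_i$, and so is a multiple of $v$. Hence, over a domain,
\begin{equation}\label{eq:schur}
\mf s(gv)=\Ad(g)(\mf q\otimes S)\text{ determines }gv\text{ up to a unit}.
\end{equation}

Let $w=Av$ with $A\in Y(R)$ and $\hgt\NL(w)\ge3$. We put
\[
\mc L(w)=\mf s(w)[q^{-1}]\subset\mf k\otimes R\ls{q^{-1}} .
\]

\begin{lem}\label{lem:isform}
The algebra $\mc L(w)$ is a singular form. The inclusion induces the isomorphism over $R\ls{q^{-1}}$ in Definition~\ref{def:singular}. The isomorphism over $R\ls q$ can be chosen so that it identifies the completion of $\mf s(w)$ with $\widehat{\mf q}_R$.
\end{lem}

\begin{proof}
On small affine open sets $V\subseteq U_w$ we have $w=c\,n\gamma v$, where $c$ is a unit, $n\in\hN^-$, and $\gamma$ is a product of elements of the $G_i$. Put $g=n\gamma\alpha_x^\vee(c)$. The algebras $\Ad(g)(\mf q\otimes\mc O_V)$ glue to a vector bundle on $U_w\times\mb A^1$, whose module of sections is $\mf s(w)$. So $\mc L(w)$ is finitely generated and reflexive, and satisfies (2).

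The intersection of $\mc L(w)_V$ with $\mf k\otimes\mc O_V[[q^{-1}]]$ is $\Ad(n)(\mf k\otimes\mc O_V[q^{-1}])$. These intersections form a vector bundle on $U_w\times\Spec\mb C[q^{-1}]$ with completion $\mf k\otimes\mc O[[q^{-1}]]$. Lemma~\ref{lem:extension} gives the claim at $q=\infty$.

On $V$ we have $A=gp$ with $p\in P(V)$. The map $\phi=\Ad(p)^{-1}\Ad(g)^{-1}$ identifies the completion of $\mf s(w)_V$ with $\widehat{\mf q}_{\mc O(V)}$. It is characterized by the condition that $\xi A-A\phi(\xi)$ is a scalar multiple of $A$, so these local maps glue. Lemma~\ref{lem:extension} gives the claim at $q=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:affine}}

By Theorem~\ref{thm:rao} and \eqref{eq:free}, the ideals in question come from points $w=Av$ with $A\in Y_T(R)$ and $\hgt\NL(w)\ge3$, and the orbit of every such point occurs. We proceed in three steps.

\emph{Step 1: two such points give the same linkage class if and only if $w'$ lies in $G(R)w$ or $G(R)\rho w$.} The condition is sufficient by Theorem~\ref{thm:rao}. It is necessary for the licci class by \eqref{eq:unimodular}.

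Suppose that $\NL(w)\ne R$. We claim that $A$ is primitive. If not, then after translating $A$ on both sides, some $\Delta_i(A)$ is a unit. As $T\setminus\{i\}$ is of finite type, Lemma~\ref{lem:bigcell} writes $A$ as a product of invertible operators. So $A$ is injective modulo $\mf m$, which contradicts $Av\equiv0$.

If $w'$ gives the same linkage class, then it is stably equivalent to $w$ or to $w^\sharp$. Theorem~\ref{thm:cancel} shows that $w'\in G(R)w$ in the first case. In the second case it shows that $d=t$ and $w'\in G(R)\rho w$.

In particular, the equivalence class of $\mc L(w)$ depends only on the linkage class.

\emph{Step 2: injectivity.} Suppose that $\mc L(w)$ and $\mc L(w')$ are equivalent. After applying a diagonal automorphism to $w$, they are isomorphic. By Lemma~\ref{lem:isform}, an isomorphism is given by an element of $H(R\ls{q^{-1}})$. Moving $w$ by this element, we may assume that $\mc L(w)=\mc L(w')=\mc L$.

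The completions of $\mf s(w)$ and $\mf s(w')$ are two conjugates of $\widehat{\mf q}_R$ in $\mc L\otimes R\ls q$. By Lemma~\ref{lem:generation}, they are conjugate under the elementary subgroup. The stabilizer of a lattice is open, so by Lemma~\ref{lem:approx} they are conjugate under an automorphism of $\mc L$. This automorphism is again given by an element of $H(R\ls{q^{-1}})$. Moving $w$ once more, we obtain $\mf s(w)=\mf s(w')$.

By \eqref{eq:schur}, $w'$ and $w$ differ by a unit on $U_w\cap U_{w'}$, and hence by a unit of $R$.

\emph{Step 3: surjectivity.} Let $\mc L$ be a singular form, with isomorphisms $\phi^+$ over $R\ls q$ and $\phi^-$ over $R\ls{q^{-1}}$. Let $U$ be the open set of primes $\mf p$ at which $\mc L_{\mf p}$ is trivial. Its complement has codimension at least three. Put $\mf s=\mc L\cap(\phi^+)^{-1}(\widehat{\mf q}_R)$.

Choose a trivialization $\psi$ of $\mc L$ over a small affine open set $V\subseteq U$. Lemma~\ref{lem:generation}, applied to $(\phi^+\psi)^{-1}$, lets us change $\psi$ so that it carries $\mf q\otimes\mc O_V$ to $\mf s_V$. The same lemma gives $\phi^-\psi=g$ or $g\rho$, with $g\in G(\mc O(V))$. Thus $\phi^-(\mf s_V)=\mf s(gv)$.

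By \eqref{eq:schur}, the points $gv$ agree on overlaps up to units. Since $R$ is factorial, they can be rescaled so that they glue to a map $U\to C^0$. This map extends to $w\in C(R)$. We have $\hgt\NL(w)\ge3$ and $\phi^-(\mc L)=\mf s(w)[q^{-1}]$.

It remains to show that $E(w)$ is free. The bundle of semisimple quotients of $\mf s/q\mf s$ on $U$ is $\mf{sl}(w^*\mc E)$, and $\phi^+$ identifies it with $\mf{sl}(F_2)\otimes\mc O_U$. As $U$ is connected, $w^*\mc E$ or its dual is the tensor product of $F_2$ with a line bundle. Line bundles on $U$ are trivial, so $E(w)$ is free.

This proves the bijection. Applying it to the localizations of $R$ gives the statement about the non-licci locus.\qed

\subsection{Vector bundles on projective space}

Theorem~\ref{thm:affine} reduces the construction of non-licci ideals to that of bundles.

\begin{cor}\label{cor:bundles}
Let $n=\dim R$, and let $\mc V$ be a vector bundle of rank at most six on $\mb P^n_{\mb C}$ that is not a sum of line bundles. Then $\mc V$ gives a linkage class of perfect ideals in $R$ with non-licci locus $\{\mf m\}$. This class contains an ideal with Betti numbers $(1,6,8,3)$.
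\end{cor}

\begin{proof}
Add to $\mc V$ the line bundle $\det\mc V^{-1}$ and at least one trivial summand, to reach rank eight. The inclusion $\mf{sl}_8\subset\mf k=E_7$ turns this $\SL_8$-bundle into a bundle of Lie algebras having $\mc V$ as a direct summand.

Let $x_1,\dots,x_n$ be a regular system of parameters. Pull the bundle back along
\[
[x_1:\dots:x_n:q-1]\colon\ \Spec R[q^{\pm1}]\setminus\{(\mf m,q-1)\}\longrightarrow\mb P^n,
\]
and let $\mc L$ be the module of sections. By the Quillen-Suslin theorem, the bundle is trivial on each coordinate chart. The chart $q-1\ne0$ gives condition (1) of Definition~\ref{def:singular}. The other charts show that $\mc L_{\mf p}$ is trivial for $\mf p\ne\mf m$.

The module $\Gamma_*(\mc V)$ is not free. By flat base change, $\mc L$ is not free at $(\mf m,q-1)$. So Theorem~\ref{thm:affine} gives an ideal with deviation and type at most three, and with non-licci locus $\{\mf m\}$. Both bounds are attained, because for a Dynkin diagram $A$ is invertible and the ideal is licci.
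\end{proof}

In particular, an upper bound for the height of the non-licci locus of six-generated perfect ideals of height three would prove that rank two bundles on $\mb P^n$ split for all large $n$, as Hartshorne conjectured \cite{Hartshorne}.

The two examples singled out in \cite[\S6]{GNW1} are the $2\times2$ minors of a generic $2\times4$ matrix and of a generic symmetric $3\times3$ matrix. By Theorem~\ref{thm:structure}, their resolutions are $\mb F(A)$ for points $A$ of the scheme $Y$ of type $E_7^{(1)}$. By Theorem~\ref{thm:affine}, each of their linkage classes is determined by a singular form of the loop algebra of $E_7$. We have not computed these two forms.

\section{Next steps}\label{sec:next}

Our results concern local rings over $\mb C$ and ideals of height three. We have not treated homogeneous liaison. There the moves of \S\ref{sec:classify} are constrained by degrees, so that a general move need not exist.

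For ideals of height $c>3$, the natural graph has an $x$-arm of length $c-2$. The argument of \S\ref{sec:classify} uses little about this arm. What we lack is an analogue of Proposition~\ref{prop:data}, whose proof depends on $T\setminus\{x\}$ being of type A.

Finally, when $T$ is of indefinite type, Theorem~\ref{thm:rao} gives a complete invariant but not a list of its values. It would be interesting to find a finitely generated object that represents the orbit, as the singular form does in affine type.

\appendix
\section{Some lemmas on loop algebras}\label{sec:appendix}

We keep the notation of \S\ref{sec:affine}. Let $\widetilde H$ be the simply connected cover of $H$, and let $T_H\subset H$ be the maximal torus. The \emph{elementary subgroup} of $H(S\ls q)$ is the subgroup generated by the root elements.

\begin{lem}\label{lem:generation}
Let $S$ be a regular local $\mb C$-algebra. The elementary subgroup of $H(S\ls q)$ is normal. Every element of $H(S\ls q)$ can be written both as $\gamma b$ and as $b'\gamma'$, where $\gamma,\gamma'$ are products of elements of the $G_i(S)$, and $b,b'$ lie in $\hN^+(S)T_H(S)\langle\rho\rangle$.

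The same holds for $q^{-1}$ and $\hN^-$. If $S=R_{\mf p}$ and the element is defined over a neighborhood of $\mf p$, then these factorizations hold over a smaller neighborhood.
\end{lem}

\begin{proof}
We first show that every $g\in\widetilde H(S\ls q)$ is a product of root elements. This is true over the residue field, and root elements lift, so we may assume that $g$ reduces to the identity. The big cell of the loop group is open \cite[\S2.3]{Zhu}, so
\[
g\in\widetilde H(S[q^{-1}])\,\widetilde H(S[[q]]).
\]
Over a local ring, such as $S$ or $S[[q]]$, the group $\widetilde H$ is generated by root elements. By Stavrova's homotopy invariance theorem \cite[Theorem 1.1]{Stavrova}, which applies to groups of isotropic rank at least two over regular rings containing a field, $\widetilde H(S[q^{-1}])$ is generated by $\widetilde H(S)$ and root elements. This proves the claim. The elementary subgroup is thus the image of $\widetilde H(S\ls q)$, and it is normal.

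In type $E_8$ we have $\widetilde H=H$. In type $E_7$ the quotient by the elementary subgroup embeds in $S\ls q^\times$ modulo squares, because $S\ls q$ is factorial. This group is generated by $S^\times$ and $q$, whose classes come from $T_H(S)$ and $\rho$.

A root element over $S\ls q$ is a product of an element of $\hN^+(S)$ and finitely many elements of real root groups. Each of the latter is a product of elements of the $G_i(S)$. As in \S\ref{sec:background}, the factors from $\hN^+T_H\langle\rho\rangle$ can be collected on either side.

For the last claim, $\gamma$ involves only finitely many elements of $S$, so it is defined near $\mf p$. The element $b=\gamma^{-1}g$ is then defined near $\mf p$ as well. It has the required form there because it does over $S$, and $R$ is a domain.
\end{proof}

\begin{lem}\label{lem:extension}
Let $U\subseteq\Spec R$ have complement of codimension at least three. Let $\mc M$ be a vector bundle on $U\times\Spec\mb C[s]$, with an isomorphism from its $s$-adic completion to $\mc O_U[[s]]^N$. Then $M=\Gamma(\mc M)$ is a finitely generated $R[s]$-module, and $M\otimes R[[s]]\to R[[s]]^N$ is an isomorphism.
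\end{lem}

\begin{proof}
Both $M$ and $H^1(\mc M)$ are finitely generated over $R[s]$, by Grothendieck's finiteness theorem \cite[Theorem 9.5.2]{BS}. We have $\mc M/s\mc M\cong\mc O_U^N$ and $H^1(U,\mc O)=0$. So $s$ acts surjectively on $H^1(\mc M)$, and therefore bijectively. Hence $M/s^nM=\Gamma(\mc M/s^n\mc M)=(R[s]/s^n)^N$ for all $n$.
\end{proof}

\begin{lem}\label{lem:approx}
Let $\mc L$ be a singular form. The $q$-adic closure of $\Aut(\mc L)$ in $\Aut(\mc L\otimes R\ls q)$ contains the elementary subgroup.
\end{lem}

\begin{proof}
The elementary subgroup is normal, so it does not depend on how $\mc L\otimes R\ls q$ is trivialized. The intersection of $\mc L$ with $\mf k\otimes R[[q]]$ is a finitely generated $R[q]$-module with completion $\mf k\otimes R[[q]]$. Its localization at $(\mf m,q)$ is therefore a form of $\mf k$ over a regular local ring. This form is trivial over the fraction field, by Definition~\ref{def:singular}(2).

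Over a regular local ring containing an infinite field, a generically trivial torsor under a reductive group is trivial \cite{FP}. So there is $f\in R[q]$, with $f(0)$ a unit, such that
\[
\mc L[1/f]\cong\mf k\otimes R[q^{\pm1},1/f].
\]
Let $e_\alpha\in\mf k$ be a root vector, and choose $N$ with $f^Ne_\alpha\in\mc L$. For $r\in R[q^{\pm1}]$, the root element $\exp\ad(rf^Ne_\alpha)$ is an automorphism of $\mc L$. Since $f$ is a unit in $R[[q]]$, the elements $rf^N$ are dense in $R\ls q$. Hence the closure contains every root element.
\end{proof}

\begin{thebibliography}{KMMNP}

\bibitem[BS]{BS} M. Brodmann and R. Sharp, \emph{Local cohomology}, 2nd ed., Cambridge University Press, 2013.

\bibitem[CVW]{CVW} L. W. Christensen, O. Veliche and J. Weyman, \emph{Free resolutions of Dynkin format and the licci property of grade 3 perfect ideals}, Math. Scand. 125 (2019).

\bibitem[FP]{FP} R. Fedorov and I. Panin, \emph{A proof of the Grothendieck-Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES 122 (2015).

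\bibitem[GNW1]{GNW1} L. Guerrieri, X. Ni and J. Weyman, \emph{An ADE correspondence for grade three perfect ideals}, arXiv:2407.02380.

\bibitem[GNW2]{GNW2} L. Guerrieri, X. Ni and J. Weyman, \emph{The linkage class of a grade three complete intersection}, arXiv:2412.00399.

\bibitem[Ha]{Hartshorne} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem[HU]{HU} C. Huneke and B. Ulrich, \emph{The structure of linkage}, Ann. of Math. 126 (1987).

\bibitem[JM]{JM} M. Johnson and P. Mantero, \emph{Ubiquity of complete intersection liaison classes}, arXiv:1411.3393.

\bibitem[Kac]{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem[KP]{KP} V. Kac and D. Peterson, \emph{Regular functions on certain infinite-dimensional groups}, in Arithmetic and Geometry II, Birkh\"auser, 1983.

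\bibitem[Kas]{Kashiwara} M. Kashiwara, \emph{The flag manifold of Kac-Moody Lie algebra}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins University Press, 1989.

\bibitem[KMMNP]{KMMNP} J. Kleppe, J. Migliore, R. Mir\'o-Roig, U. Nagel and C. Peterson, \emph{Gorenstein liaison, complete intersection liaison invariants and unobstructedness}, Mem. Amer. Math. Soc. 154 (2001).

\bibitem[Mo]{Mokler} C. Mokler, \emph{The $\mb F$-valued points of the algebra of strongly regular functions of a Kac-Moody group}, arXiv:math/0205067.

\bibitem[MR]{MR} B. M\"uhlherr and M. Ronan, \emph{Local to global structure in twin buildings}, Invent. Math. 122 (1995).

\bibitem[Na]{Nagel} U. Nagel, \emph{Even liaison classes generated by Gorenstein linkage}, J. Algebra 209 (1998).

\bibitem[No]{Nollet} S. Nollet, \emph{Even linkage classes}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem[PS]{PS} C. Peskine and L. Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques I}, Invent. Math. 26 (1974).

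\bibitem[Ra]{Rao} A. P. Rao, \emph{Liaison equivalence classes}, Math. Ann. 258 (1981).

\bibitem[St]{Stavrova} A. Stavrova, \emph{$\mb A^1$-invariance of non-stable $K_1$-functors in the equicharacteristic case}, Indag. Math. 33 (2022); arXiv:1912.05424.

\bibitem[W1]{W89} J. Weyman, \emph{On the structure of free resolutions of length 3}, J. Algebra 126 (1989).

\bibitem[W2]{W18} J. Weyman, \emph{Generic free resolutions and root systems}, Ann. Inst. Fourier 68 (2018).

\bibitem[Zh]{Zhu} X. Zhu, \emph{An introduction to affine Grassmannians and the geometric Satake equivalence}, in Geometry of Moduli Spaces and Representation Theory, IAS/Park City Math. Ser. 24, 2017.

\end{thebibliography}

\end{document}
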